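\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\HH{\mathcal{H}}
\def\Q{\mathcal{P}}
\def\T{\mathcal{T}}
\def\I{\mathsf{I}}
\def\J{\mathsf{J}}
\def\s{\sigma}
\def\w{\omega}
\def\ep{\varepsilon}
\def\ii{\mathrm{i}}
\def\Sig{\Sigma_T}
\def\glr{\mathrm{GL}_d(\R)}

\begin{document}

\title[Marstrand's theorem for Oseledets subspaces]{Marstrand's projection theorem for Oseledets subspaces and subadditive equilibrium states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
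We prove that, in the absence of a linear obstruction, the Oseledets subspaces of a matrix cocycle satisfy the full Marstrand--Mattila projection theorem for all Borel sets and measures. No lower bound on the dimension of their distribution is needed. The result applies to equilibrium states of singular value potentials, to Furstenberg measures, and to Cantor sets of directions. We deduce that a strongly irreducible and proximal self-affine measure of dimension greater than one has an absolutely continuous projection onto every line.
\end{abstract}

\maketitle

\section{Introduction}

Given a matrix cocycle $\A$ over a mixing subshift of finite type $(\Sig,\s)$ and a number $s\geq 0$, an \textit{equilibrium state} of the singular value potential is an invariant measure which maximizes
$$h_\mu(\s)+\lim_{n\to\infty}\frac1n\int\log\varphi^s(\A^n)\,d\mu,$$
where $\varphi^s$ is the singular value function. For large classes of cocycles there is exactly one such measure $\mu_{\A,s}$; see \cite{Fe11,KM,Park}. Call and Park \cite{CP1} established the $K$-property for many of them, and the Bernoulli property followed in \cite{Mor21,CP2}. As abstract processes, these measures are therefore as random as they can be.

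Their main use is in dimension theory, where a geometric kind of randomness is needed. The Ledrappier--Young formula \cite{BK,Fe23} expresses the dimension of a measure on a self-affine set through its projections along the Oseledets subspaces of the cocycle. If these subspaces were uniformly distributed, the projections would be described by the theorem of Marstrand and Mattila \cite{Mar,Mat}. In this paper we show that they behave exactly as if they were.

For a subspace $W\subset\R^d$, let $\pi_W$ be the orthogonal projection onto $W^\perp$. For a finite Borel measure $m$, let $\dim m=\inf\{\dim_HE: m(E)>0\}$. We say a random subspace $W$ of codimension $k$ has the \textit{Marstrand property} if for every nonzero finite Borel measure $m$ on $\R^d$, almost surely,
$$\dim\pi_Wm=\min\{k,\dim m\},\quad\text{and $\pi_Wm$ is absolutely continuous if }\dim m>k.$$
By Frostman's lemma, every Borel set $E$ then satisfies $\dim_H\pi_WE=\min\{k,\dim_HE\}$ almost surely, and $\pi_WE$ almost surely has positive $k$-dimensional volume if $\dim_HE>k$.

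The law of an Oseledets subspace is often singular, and its dimension can be arbitrarily small. This has been dealt with in two ways. One is to assume that the law has large dimension compared with $m$, and to use the exceptional set estimates of Kaufman and Falconer \cite{Kau,Fal}; see \cite{BK,FK}. Estimates which use only the dimension of the law cannot give the Marstrand property \cite{KaM}; the sharp planar estimate of this type is due to Ren and Wang \cite{RW}. The other is to assume that $m$ is special. For self-affine measures, the dimension problem was treated by B\'ar\'any, Hochman and Rapaport \cite{BHR} in the plane, by Rapaport \cite{Rap} in $\R^3$, and recently by Li, Pan and Zhang \cite{LPZ} in $\R^d$. Orponen \cite{Orp} and Wu \cite{Wu} showed that planar measures which are suitably uniform across scales have very few exceptional directions. We make neither kind of assumption.

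Let $\s$ be an invertible ergodic transformation of a standard probability space $(\Omega,\B,\PP)$. Let $\F\subset\B$ be a $\s$-algebra, thought of as the past, such that $\F_n:=\s^{-n}\F$ increases to $\B$. We call $\A\colon\Omega\to\glr$ \textit{adapted} if it is $\F_1$-measurable and $\|\A^{\pm1}\|$ is bounded. Let $\lambda_1>\dots>\lambda_r$ be its distinct Lyapunov exponents, let $E_1\oplus\dots\oplus E_r$ be the Oseledets splitting, and put
$$W_i=E_{i+1}\oplus\dots\oplus E_r,\qquad k_i=\operatorname{codim}W_i\qquad(1\leq i<r).$$
We say $W_i$ is \textit{free} if almost every conditional measure $\PP(\,\cdot\mid\F)$ has the following property: for each subspace $U$ of dimension $k_i$, the event $W_i\cap U=\{0\}$ has positive probability. This is a weak form of the Marstrand property in which only linear subspaces are tested.

\begin{thmx}\label{thm: A}
Let $\A$ be an adapted cocycle and let $1\leq p<r$. If $W_1,\dots,W_p$ are free, then $W_p$ has the Marstrand property.
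\end{thmx}

No mixing, separation or Diophantine condition is required, and the exponents need not be simple. The remaining results are applications. The first concerns subadditive equilibrium states; see Section \ref{sec: prelim} for the definitions.

\begin{thmx}\label{thm: B}
Let $\A\colon\Sig\to\glr$ be either
\begin{enumerate}
\item a locally constant cocycle over a full shift, all of whose exterior powers are strongly irreducible, or
\item a H\"older continuous, fiber-bunched and typical cocycle.
\end{enumerate}
Then for every $s\geq0$, all the Oseledets subspaces $W_i$ of $(\A,\mu_{\A,s})$ have the Marstrand property. The same holds for the Gibbs state of any H\"older potential.
\end{thmx}

In particular, if the measure that an equilibrium state induces on a self-affine set has dimension greater than $k_i$, then almost all of its projections along $W_i$ are absolutely continuous, whenever the linear parts satisfy (1).

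\begin{thmx}\label{thm: C}
The following random subspaces have the Marstrand property.
\begin{enumerate}
\item The subspace $W_p$ of an i.i.d.\ product with compactly supported law on $\glr$, provided the support acts irreducibly on $\wedge^{k_i}\R^d$ for all $i\leq p$.
\item In the space of real polynomials of degree less than $d$, the kernel of
$$f\mapsto\big(f(\tau),f'(\tau),\dots,f^{(k-1)}(\tau)\big),\qquad 1\leq k<d,$$
where the law of $\tau\in[0,1)$ is ergodic and of positive entropy for $\tau\mapsto b\tau \bmod 1$, for some integer $b\geq2$.
\end{enumerate}
\end{thmx}

Part (1) covers the Furstenberg measures, on all Grassmannians, of compactly supported Zariski dense random walks on $\mathrm{SL}_d(\R)$. For Lebesgue measure, the dimension statement in (2) is the restricted projection theorem of Gan, Guo and Wang \cite{GGW} for the moment curve, which they proved by decoupling. For singular measures, (2) seems to be new already in the plane. It says, for instance, that if $E\subset\R^2$ is any Borel set with $\dim_HE>1$, then $\{x+\tau y:(x,y)\in E\}$ has positive length for almost every $\tau$ in the middle-third Cantor set.

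When $m$ is self-affine and $k=1$, we can remove the exceptional set altogether.

\begin{thmx}\label{thm: D}
Let $m=\sum_aq_af_am$ be the self-affine measure of finitely many invertible affine contractions $f_a$ of $\R^d$ with positive weights $q_a$. Suppose the linear parts generate a strongly irreducible and proximal semigroup. If $\dim m>1$, then the orthogonal projection of $m$ onto every line is absolutely continuous.
\end{thmx}

The dimension of such projections was computed, under separation and further hypotheses, in \cite{BHR,Rap,BKK}. Absolute continuity of projections for classes of planar self-affine measures is studied by Algom, Rodriguez Hertz and Wang \cite{ARW}.

To prove Theorem \ref{thm: A}, we test the projection of a point $x$ against a bounded function of high frequency, and reveal the random subspace one step at a time. This gives a martingale for each $x$. If its mean is not small, the martingale must hardly move at most steps. We show that this cannot happen at the same step for two points of a fiber whose distance matches that step. Hence each fiber contains very few bad points. Comparing two nearby points to force cancellation is the idea of Dolgopyat \cite{Dol}, used for fractal measures by Dyatlov and Jin \cite{DJ}. The final count is in the spirit of the Erd\H{o}s--Kahane argument \cite{PSS}. We were also guided by Wu's comparison of nearby directions \cite{Wu}.

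Section \ref{sec: prelim} collects preliminaries. Section \ref{sec: smoothing} proves the main estimate, Proposition \ref{prop: main}. The theorems are deduced in Section \ref{sec: proofs}.

\section{Preliminaries}\label{sec: prelim}

We write $\A^n(\w)=\A(\s^{n-1}\w)\cdots\A(\w)$, and $X\lesssim Y$ when $X\leq CY$ for a constant $C$.

\subsection{Adapted cocycles}\label{sec: adapted}
Let $\A$ be adapted, fix $p<r$, and put $k=k_p$. We use Oseledets' theorem in the following form \cite{Arn}: almost surely, $|\A^nv|=e^{n\lambda_i+o(n)}|v|$ uniformly in $v\in E_i$, and the projections of the splitting at $\s^n\w$ have norm $e^{o(n)}$. The matrix $\A^n$ is $\F_n$-measurable. The spaces $E_1\oplus\dots\oplus E_i$ are determined by the backward iterates, so they are $\F$-measurable.

For Theorem \ref{thm: B}(2) we need to allow a change of coordinates. We call $\Theta\colon\Omega\to\glr$ a \textit{fast frame} if $\|\Theta^{\pm1}\|$ is bounded and there are $\F_n$-measurable matrices $\Theta_n$ with
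\begin{equation}\label{eq: frame}
\|\Theta-\Theta_n\|\lesssim e^{-\beta n}\quad(n\geq0),\qquad\text{for some }\beta>\lambda_1-\lambda_r.
\end{equation}
We will prove Theorem \ref{thm: A} for $\Theta^{-1}W_p$, where $\Theta$ is any fast frame.

Fix an orthogonal decomposition $\R^d=V_1\oplus\dots\oplus V_r$ with $\dim V_i=\dim E_i$. The components of $y$ in $V_i$ and in $V_{>i}=\bigoplus_{j>i}V_j$ are written $y_i$ and $y_{>i}$. Choose an $\F$-measurable orthogonal matrix $O$ taking $E_1\oplus\dots\oplus E_i$ to $V_{\leq i}$ for all $i$. Replace $\A$ by $(O\circ\s)\A O^{-1}$ and $\Theta$ by $O\Theta$. This preserves adaptedness, freeness and the subspace $\Theta^{-1}W_p$. So we assume that $\A$ is block upper triangular.

Let $D_n$ be the block diagonal part of $\A^n$, with blocks $D_{n,i}$. Let $Q_{n,i}$ be the block of $\A^n$ on $V_{>i}$, so that $(\A^ny)_{>i}=Q_{n,i}y_{>i}$. Let $u(\w)$ be the block upper unipotent matrix which takes each $E_i(\w)$ onto $V_i$. Then $(u\circ\s^n)\A^n=D_nu$. The matrix $u_n:=D_n^{-1}\A^n$ is $\F_n$-measurable, and
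\begin{equation}\label{eq: u}
u-u_n=D_n^{-1}(u\circ\s^n-I)\A^n .
\end{equation}
Let $\Pi$ be the orthogonal projection onto $V_{\leq p}=\R^k$. The map
$$\varpi=\varpi_\w:=\Pi\,u(\w)\,\Theta(\w)\colon\R^d\to\R^k$$
has kernel $\Theta^{-1}W_p$, so we may use it in place of the orthogonal projection.

By Oseledets' theorem, $\|D_{n,i}^{\pm1}\|=e^{\pm n\lambda_i+o(n)}$ and $\|Q_{n,i}\|=e^{n\lambda_{i+1}+o(n)}$. Fix $0<g<\min_i(\lambda_i-\lambda_{i+1})$. Let $K(\w)<\infty$ be the least number such that
$$\|u^{\pm1}\|\leq K(\w),\qquad \|D_{n,i}^{-1}\|\,\|Q_{n,i}\|\leq K(\w)e^{-gn}\quad(n\geq0,\ i<r).$$
If $y\in W_p(\w)$, then $uy$ lies in $V_{>p}$ and equals $(uy_{>p})_{>p}$. Hence
\begin{equation}\label{eq: angle}
|y|\leq K(\w)^2|y_{>p}|\qquad(y\in W_p(\w)).
\end{equation}
Put $\Lambda=\sup\|\A\|\|\A^{-1}\|$ and $\kappa_n=\max_i\|D_{n,i}\|\|D_{n,i}^{-1}\|$. The sequence $\kappa_n=e^{o(n)}$ is submultiplicative along orbits.

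Let $\eta=(\eta_1,\dots,\eta_p)\in\R^k$ be a frequency whose blocks are all nonzero. For $y\in\R^d$ and $v\in\R^k$, define
$$\eta_i^{(n)}=(D_{n,i}^{-1})^{*}\eta_i,\qquad |y|_n=\sum_{i\leq p}|\eta_i^{(n)}|\,|(\A^ny)_{>i}|,\qquad \|v\|_\eta=\sum_{i\leq p}|\eta_i||v_i|.$$
The seminorm $|\cdot|_n$ is $\F_n$-measurable. It measures how much of the phase $\eta\cdot\Pi uy$ is still undetermined at time $n$, because \eqref{eq: u} gives
\begin{equation}\label{eq: phase}
\eta\cdot\Pi(u-u_n)y=\sum_{i\leq p}\big\langle\eta_i^{(n)},(u\circ\s^n)(\A^ny)_{>i}\big\rangle.
\end{equation}

\begin{lem}\label{lem: norms}
Write $K_n=K\circ\s^n$. For $y\in\R^d$ and $n'\geq n\geq0$,
\begin{enumerate}
\item $|y|_n\leq\Lambda|y|_{n+1}$ and $|y|_{n'}\leq K_ne^{-g(n'-n)}|y|_n$;
\item $|\eta\cdot\Pi(u-u_n)y|\leq K_n|y|_n$ and $\|\Pi(u-u_n)y\|_\eta\leq\kappa_nK_n|y|_n$;
\item if $y\in W_p$, then $|\eta||y|\leq K_n^2\,\|\A^n\|\|(\A^n)^{-1}\|\,|y|_n$.
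\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows term by term from the cocycle relations for $D_{n,i}$ and $Q_{n,i}$. Part (2) follows from \eqref{eq: phase}, \eqref{eq: u} and the inequality $|\eta_i|\leq\|D_{n,i}\||\eta_i^{(n)}|$. For (3), use the same inequality and apply \eqref{eq: angle} to $\A^ny\in W_p(\s^n\w)$.
\end{proof}

\subsection{Cocycles over subshifts of finite type}
A cocycle over $\Sig$ is \textit{locally constant} if $\A(x)$ depends only on $x_0$. A set of matrices is \textit{strongly irreducible} if it preserves no finite union of proper nonzero subspaces. A semigroup is \textit{proximal} if a sequence of scalar multiples of its elements converges to a matrix of rank one.

We give $\Sig$ the usual metric with base $1/2$. An $\alpha$-H\"older cocycle is \textit{fiber-bunched} if $\|\A\|\|\A^{-1}\|<2^\alpha$ everywhere. In that case the \textit{holonomies}
$$H^{s}_{x,y}=\lim_{n\to+\infty}\A^n(y)^{-1}\A^n(x),\qquad H^{u}_{x,y}=\lim_{n\to-\infty}\A^n(y)^{-1}\A^n(x)$$
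exist for $y$ in the stable, respectively unstable, set of $x$. They compose transitively and intertwine the cocycle. On pairs which agree in all coordinates $j\geq0$, respectively $j\leq0$, they are called \textit{local}. Local holonomies are continuous in $(x,y)$ and satisfy $\|H^{s/u}_{x,y}-I\|\lesssim d(x,y)^\alpha$; see \cite{BV,Park}.

We use \textit{typical} in the sense of \cite{Park,CP1}, following \cite{BV}. Our arguments need only two parts of the definition:
\begin{itemize}
\item (pinching) there is a periodic point $o$ whose return matrix $P$ has real eigenvalues of distinct moduli;
\item (twisting) there is a homoclinic point $z$ of $o$ such that all minors of $H^s_{z,o}H^u_{o,z}$ in the eigenbasis of $P$ are nonzero.
\end{itemize}

\subsection{Equilibrium states and previously known results}
If $\alpha_1\geq\dots\geq\alpha_d$ are the singular values, then $\varphi^s=\alpha_1\cdots\alpha_{\lfloor s\rfloor}\alpha_{\lceil s\rceil}^{s-\lfloor s\rfloor}$ for $s\leq d$, and $\varphi^s=|\det|^{s/d}$ for $s>d$. In both cases of Theorem \ref{thm: B} this potential has bounded distortion and is quasi-multiplicative \cite{KM,Park}. By \cite[Theorem 5.5]{Fe11}, any such potential has a unique equilibrium state, which is ergodic and has the Gibbs property: $\mu_{\A,s}[x_0\dots x_{n-1}]$ is uniformly comparable to $e^{-n\mathsf P}\varphi^s(\A^n(x))$, where $\mathsf P$ is the pressure.

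Since $\varphi^s$ is submultiplicative and $\A^{-1}$ is bounded, the measure $\mu=\mu_{\A,s}$ satisfies
\begin{equation}\label{eq: Q}
\mu[\I\J]\leq C_0\,\mu[\I]\mu[\J],\qquad\mu[\I a]\geq C_0^{-1}\mu[\I]
\end{equation}
for all admissible words $\I\J$ and $\I a$, where $a$ is a symbol. Gibbs states of H\"older potentials also satisfy \eqref{eq: Q}.

For Theorem \ref{thm: D} we use results of Guivarc'h--Raugi and Le Page.

\begin{prop}[{\cite[Part A, Chapters III and V]{BL}}]\label{prop: LP}
Consider an i.i.d.\ product whose law has finite support generating a strongly irreducible and proximal semigroup. Then $\dim E_1=1$. Moreover, for each $\ep>0$, the probability that $\big|\log|\xi\circ\A^n|-n\lambda_1\big|>\ep n$ decays exponentially in $n$, uniformly over linear functionals $\xi$ of norm one.
\end{prop}

\section{Martingales and the smoothness of projections}\label{sec: smoothing}

We keep the notation of Subsection \ref{sec: adapted} and assume that $W_1,\dots,W_p$ are free.

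\subsection{Tame times of a martingale}
Let $\HH_0\subset\dots\subset\HH_J=\B$ be $\s$-algebras, and put $\HH_j=\B$ for $j>J$. Let $Z$ be a bounded random vector in a separable complex Hilbert space, and let $Z_j=\E[Z\mid\HH_j]$. Given $\gamma>0$, define backwards
$$M_J=\|Z\|^2,\qquad M_j=\max\big\{\|Z_j\|^2,\ e^{-\gamma}\E[M_{j+1}\mid\HH_j]\big\}.$$
We call $j<J$ \textit{tame} for $Z$ if the first term in the maximum is strictly larger than the second. This event is $\HH_j$-measurable.

\begin{lem}\label{lem: tame}
Let $\mathsf n(Z)$ be the number of indices $j<J$ which are not tame. Then
$$\|\E Z\|^2\leq\E\big[\|Z\|^2e^{-\gamma\mathsf n(Z)}\big].$$
If $j$ is tame, then $Z_j\neq0$ and
\begin{equation}\label{eq: tame}
\E\big[\|Z_{j+l}-Z_j\|^2\mid\HH_j\big]\leq(e^{\gamma l}-1)\|Z_j\|^2\qquad(l\geq0).
\end{equation}
\end{lem}

\begin{proof}
By Jensen's inequality $\|Z_j\|^2\leq\E[M_{j+1}\mid\HH_j]$. Thus $M_j\leq\E[M_{j+1}\mid\HH_j]$, with an extra factor $e^{-\gamma}$ when $j$ is not tame. Iterating from $\|\E Z\|^2\leq\E M_0$ gives the first claim. We always have $M_j\geq e^{-\gamma l}\E[\|Z_{j+l}\|^2\mid\HH_j]$. At a tame index $M_j=\|Z_j\|^2>0$, and \eqref{eq: tame} follows by orthogonality.
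\end{proof}

The next lemma says that multiplication by a regular, nonconstant phase destroys tameness.

\begin{lem}\label{lem: two}
For all $B,g>0$ and $\delta\in(0,1)$ there is $\gamma>0$ with the following property. Fix $j<J$ and work under a conditional measure given $\HH_j$. Let $\phi$ be a real random variable, let $h$ be a random operator, and let $h_l$ be $\HH_l$-measurable operators, with $h_l=h$ for $l\geq J$. Suppose that
$$\|h-e^{\ii\phi}I\|\leq\delta,\qquad\|h-h_l\|\leq Be^{-g(l-j)}\quad(l\geq j).$$
If $j$ is tame for both $Z$ and $Z'=hZ$, then $\operatorname{Var}(e^{\ii\phi})\leq9\delta^2$.
\end{lem}

\begin{proof}
We may assume that $j=0$, that $\HH_0$ is trivial, and that $\|Z_0\|=1$. Choose $q$ with $2Be^{-gq}\leq\delta/2$. For $n\in\{0,q\}$, telescoping $h$ gives
$$Z'_n-\E[hZ_0\mid\HH_n]=h_n(Z_n-Z_0)+\sum_{l\geq n}\E\big[(h_{l+1}-h_l)(Z_{l+1}-Z_0)\mid\HH_n\big].$$
By \eqref{eq: tame}, the $L^2$ norm of the right side is at most
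$$\epsilon(\gamma):=(B+2)(e^{\gamma q}-1)^{1/2}+2B\sum_{l\geq0}e^{-gl}(e^{\gamma(l+1)}-1)^{1/2},$$
which tends to $0$ with $\gamma$. In particular $\|Z_0'\|\leq2+\epsilon(\gamma)$. Applying \eqref{eq: tame} to $Z'$, we get
$$\big\|\E[hZ_0\mid\HH_q]-\E[hZ_0]\big\|_{L^2}\leq2\epsilon(\gamma)+(e^{\gamma q}-1)^{1/2}(2+\epsilon(\gamma)).$$
This is at most $\delta/2$ once $\gamma$ is small in terms of $B,g,\delta$. Also $\|hZ_0-\E[hZ_0\mid\HH_q]\|\leq2Be^{-gq}\leq\delta/2$. So $hZ_0$ is within $\delta$ of a constant vector in $L^2$, and $e^{\ii\phi}Z_0$ is within $2\delta$ of it.
\end{proof}

\subsection{Conditioning on a factor of small entropy}
Lemma \ref{lem: two} needs uniform bounds, while $K(\w)$ is unbounded. We will therefore reveal in advance all the times at which the orbit visits a large set $G$ where $K(\w)$ is bounded. Here we check that freeness largely survives this. Let $\Q_G$ be the invariant $\s$-algebra generated by the sets $\s^nG$, $n\in\Z$.

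\begin{lem}\label{lem: pinsker}
For every $f\in L^\infty$, $\big\|\E[f\mid\F\vee\Q_G]-\E[f\mid\F]\big\|_{L^1}\to0$ as $\PP(G)\to1$.
\end{lem}

\begin{proof}
By approximation, assume that $f$ is $\F_q$-measurable and $|f|\leq1$. Let $\zeta_a^b$ be the partition generated by $\s^{-n}G$, $a\leq n\leq b$. The conditional mutual information
$$I(\zeta;\F_q\mid\F)=H(\zeta\mid\F)-H(\zeta\mid\F_q)$$
increases when $\zeta$ is refined. By invariance and telescoping,
$$n\,I(\zeta_{-L}^L;\F_q\mid\F)\leq\sum_{j=0}^{n-1}I(\zeta_{-L}^{nq+L};\F_{(j+1)q}\mid\F_{jq})\leq(nq+2L+1)H(\zeta_0^0).$$
Letting $n\to\infty$ gives $I(\zeta_{-L}^L;\F_q\mid\F)\leq qH(\zeta_0^0)$. By Pinsker's inequality,
$$\big\|\E[f\mid\F\vee\zeta_{-L}^L]-\E[f\mid\F]\big\|_{L^1}\leq\big(2qH(\zeta_0^0)\big)^{1/2}.$$
Now let $L\to\infty$, and note that $H(\zeta_0^0)\to0$ as $\PP(G)\to1$.
\end{proof}

For a probability measure $\nu$ on matrices, set
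$$\Delta(\nu)=\min_{i\leq p}\ \min_{\substack{e\in V_i,\ y\in V_{>i}\\|e|=|y|=1}}\ \iint\min\{1,\langle e,(w-w')y\rangle^2\}\,d\nu(w)\,d\nu(w').$$
The integrands are uniformly bounded and uniformly Lipschitz, so $\Delta$ is weakly continuous. Let $\nu^G_\w$ be the conditional law of $u$ given $\F\vee\Q_G$. Since $\Q_G$ is invariant, $\nu^G_{\s^n\w}$ is the conditional law of $u\circ\s^n$ given $\F_n\vee\Q_G$.

\begin{lem}\label{lem: nondeg}
For every $\theta>0$ there are $\Delta_0\in(0,1)$ and $\theta_0\in(0,\theta)$ such that $\PP\{\Delta(\nu_\w^G)<\Delta_0\}<\theta$ for all sets $G$ with $\PP(G)>1-\theta_0$.
\end{lem}

\begin{proof}
Let $\nu_\w$ be the conditional law of $u$ given $\F$. Suppose $\Delta(\nu_\w)=0$. Then for some $i,e,y$ as above, $\langle e,uy\rangle$ is conditionally almost surely equal to a constant $c$. The space
$$U=(V_{\leq i}\cap e^\perp)\oplus\R(y-ce)$$
has dimension $k_i$. The map $x\mapsto(ux)_{\leq i}$, whose kernel is $W_i$, sends $U$ into $V_{\leq i}\cap e^\perp$. Hence $W_i\cap U\neq\{0\}$ conditionally almost surely. By freeness, therefore, $\Delta(\nu_\w)>0$ for almost every $\w$.

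Choose $\Delta_0$ with $\PP\{\Delta(\nu_\w)<2\Delta_0\}<\theta/2$. Lemma \ref{lem: pinsker}, applied to countably many continuous functions of $u$, shows that $\nu^G_\w\to\nu_\w$ weakly in probability as $\PP(G)\to1$. The claim follows from the continuity of $\Delta$.
\end{proof}

\subsection{The main estimate}
Fix an even Schwartz function $\psi$ on $\R^k$ such that $\widehat\psi$ is supported in $\{1/2\leq|\eta|\leq2\}$ and $\sum_{j\in\Z}\widehat\psi(2^{-j}\eta)=1$ for $\eta\neq0$. Write $\psi_R(v)=R^k\psi(Rv)$. A finite measure $\nu$ on $\R^k$ is absolutely continuous if $\sum_{j\geq0}\|\psi_{2^j}*\nu\|_{L^1}<\infty$.

\begin{prop}\label{prop: main}
Let $k<s\leq d$. There are $c>0$, $R_0$ and sets $\Omega_R\subset\Omega$ such that almost every $\w$ lies in $\Omega_R$ for all large $R$, and the following holds for $R\geq R_0$. If $m$ is a measure of mass at most one on the unit ball of $\R^d$, and $m(B(x,1/R))\leq R^{-s}$ for all $x$, then
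$$\int_{\Omega_R}\|\psi_R*\varpi_\w m\|_{L^1}\,d\PP(\w)\leq R^{-c}.$$
\end{prop}

\begin{proof}
Throughout, $R$ is large and $N=\lceil2g^{-1}\log R\rceil$. Implied constants and $o(1)$ terms are uniform in $m$ and in the points and frequencies considered.

\medskip\noindent\textbf{Step 1: Choice of constants.}
Choose $\theta>0$ so small that, for large $R$,
\begin{equation}\label{eq: theta}
\sum_{j\leq6\theta N}\binom Nj(7\Lambda)^{dj}\leq R^{(s-k)/4}.
\end{equation}
Take $\Delta_0,\theta_0$ from Lemma \ref{lem: nondeg}, and a constant $K\geq1$ with $\PP\{K(\w)>K\}<\theta_0/2$. Put
$$a=\frac1{K\Lambda},\qquad\delta=\frac{a\sqrt{\Delta_0}}{27},\qquad\Gamma=\frac{4pK^3}{\sqrt{\Delta_0}}.$$
Let $\gamma$ be given by Lemma \ref{lem: two} for $(2K,g,\delta)$. Then set
$$c_0=\frac{s-k}{4d},\qquad c_1=\min\Big\{\frac{c_0}2,\frac{\gamma\theta}{2g}\Big\},\qquad\ep=\frac{c_1}{2k},\qquad\ep'=\min\Big\{\frac\ep8,\frac\theta{2d^2}\Big\}.$$
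Finally, choose $K'$ so large that
$$G=\{\w: K(\w)\leq K,\ \ \kappa_n(\w)\leq K'e^{\ep gn/10}\text{ for all }n\geq0\}$$
has measure greater than $1-\theta_0$. We abbreviate $\Q=\Q_G$. A time $0\leq n<N$ is \textit{good} if $\s^n\w\in G$.

Let $\Omega_R$ be the set of $\w$ such that
\begin{enumerate}
\item[(i)] $K(\w)\leq\log R$, and $e^{-\beta n}\|\A^n\|\|(\A^n)^{-1}\|\leq(\log R)^{-2}$ for $n\geq\theta N$;
\item[(ii)] $\|D_{n,i}^{\pm1}\|\leq e^{\pm n\lambda_i}R^{\ep'}$ for all $i$ and all $n\leq N$;
\item[(iii)] at most $\theta N$ times $n<N$ are not good, and at most $\theta N$ have $\Delta(\nu^G_{\s^n\w})<\Delta_0$.
\end{enumerate}
By the theorems of Oseledets and Birkhoff, almost every $\w$ lies in $\Omega_R$ for all large $R$.

\medskip\noindent\textbf{Step 2: Reduction to one frequency box.}
Let $\rho=R^{-\ep}$. Take a smooth $\chi_0$ supported in $[-1,1]$ whose integer translates sum to one. The functions $t\mapsto\chi_0(2\rho^{-1}\log|t|-j)$, $j\in\Z$, restricted to each half-line, form a partition of unity on $\R\setminus\{0\}$. Keep those whose support meets $\{R^{-k}\leq|t|\leq2R\}$, and take products over the $k$ coordinates. Discard the products which vanish on the support of $\widehat{\psi_R}$.

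We are left with $O((R^\ep\log R)^k)$ multipliers $\chi$, each with $\|\check\chi\|_{L^1}\lesssim1$. Each is supported in a box with some center $\eta=(\eta^1,\dots,\eta^k)$ and half-widths $\rho|\eta^1|,\dots,\rho|\eta^k|$, where all coordinates are nonzero and $R/4\leq|\eta|\leq4R$. We will prove that
\begin{equation}\label{eq: box}
\int_{\Omega_R}\|\check\chi*\varpi_\w m\|_{L^1}\,d\PP\leq R^{-c_1}\qquad\text{for each }\chi.
\end{equation}
This suffices. Indeed, on $\Omega_R$ the measure $\varpi_\w m$ is supported in a ball of radius $O(\log R)$. Outside twice that ball, $\psi_R*\varpi_\w m$ has $L^1$ norm $O(R^{-1})$. The remaining multiplier $\widehat{\psi_R}(1-\sum\chi)$ is supported on a set of volume $O(R^{-1})$, so it contributes $O(R^{-1})$ pointwise. Since $k\ep=c_1/2$, the proposition follows with $c=c_1/3$.

Fix $\chi$. By duality, the left side of \eqref{eq: box} equals $\E\int F_\w(\varpi_\w x)\,dm(x)$. Here $F_\w$ depends measurably on $\w$, vanishes for $\w\notin\Omega_R$, satisfies $\|F_\w\|_\infty\lesssim1$, and has spectrum in a fixed box as above. From now on $\eta$ is the center of this box.

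Let $\widetilde m$ be the convolution of $m$ with the uniform probability measure on $B(0,R^{-1-c_0})$. Then
\begin{equation}\label{eq: density}
\widetilde m\text{ is supported in }B(0,2)\text{ and has density }O\big(R^{d-s+(s-k)/4}\big).
\end{equation}
By Bernstein's inequality, $F_\w\circ\varpi_\w$ has Lipschitz constant $O(R\log R)$. So replacing $m$ by $\widetilde m$ costs $O(R^{-c_0}\log R)$, which is $o(R^{-c_1})$.

\medskip\noindent\textbf{Step 3: The martingales.}
Write $F_\w(v)=e^{\ii\eta\cdot v}F^\flat_\w(v)$, and record all derivatives of the amplitude in the vector
$$\mathbf F_\w(v)=e^{\ii\eta\cdot v}\bigg(\frac{\partial^{\alpha}F_\w^\flat(v)}{\prod_l(2\rho|\eta^l|)^{\alpha_l}}\bigg)_{\alpha\in\Z_{\geq0}^k}\in\ell^2(\Z_{\geq0}^k).$$
By Bernstein's inequality, the entry of index $\alpha$ is $O(2^{-|\alpha|})$. Hence $\|\mathbf F_\w\|\lesssim1$. Let $S_l$ be the backward shift in the $l$-th index; it has norm one. As $F_\w^\flat$ is entire, Taylor's formula gives
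$$\mathbf F_\w(v'+v)=\T(v)\mathbf F_\w(v'),\qquad\T(v):=e^{\ii\eta\cdot v}\exp\Big(2\rho\sum_l|\eta^l|v^lS_l\Big).$$
The operator inside the last exponential has norm at most $2\rho\|v\|_\eta$.

For $x\in\R^d$, let $Z(x)=\mathbf F_\w(\varpi_\w x)$. The list $n_0<\dots<n_{J-1}$ of good times is $\Q$-measurable. On each event where this list is fixed, we use the filtration $\HH_j=\F_{n_j}\vee\Q$ for $j<J$, with $\HH_J=\B$. We say the good time $n_j$ is \textit{tame for $x$} if $j$ is tame for $Z(x)$. All conditional expectations are defined by fixed disintegrations, so the null sets below do not depend on $x$.

Say that $n$ has a \textit{dominant block} if there is $i\leq p$ with $|\eta_i^{(n)}|\geq\Gamma|\eta_{i'}^{(n)}|$ for all other $i'\leq p$. A good time $n$ is \textit{regular} if $n\geq\theta N$, $\Delta(\nu^G_{\s^n\w})\geq\Delta_0$, and $n$ has a dominant block.

By (ii), $\log|\eta_i^{(n)}|$ is within $\ep'\log R$ of $\log|\eta_i|-n\lambda_i$. So two given blocks are within a factor $\Gamma$ of each other for at most $2\ep'N+O(1)$ times. With (iii), this shows that on $\Omega_R$ at most $4\theta N+1$ times $n<N$ fail to be regular.

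\medskip\noindent\textbf{Step 4: A forbidden distance.}
We claim the following for almost every $\w_0\in\Omega_R$. Suppose that $\varpi_{\w_0}x=\varpi_{\w_0}x'$, and that $n$ is a regular time which is tame for both $x$ and $x'$. Then
\begin{equation}\label{eq: gap}
|\Theta(\w_0)(x'-x)|_n\notin[a,\Lambda a].
\end{equation}

Put $z=x'-x$ and $y=\Theta(\w_0)z\in W_p(\w_0)$, and suppose that $a\leq|y|_n\leq1/K$. Write $n=n_j$. We keep $y$ and $z$ fixed, and let $\w$ vary according to the conditional measure given $\HH_j$ at $\w_0$. The good times and all $\F_n$-measurable quantities are then constant. Define
$$v=\varpi_\w z,\qquad v_{n'}=\Pi u_{n'}\Theta_{n'}z,\qquad\phi=\eta\cdot\Pi uy,$$
where $n'\geq n$ runs over good times. Then $Z(x')=hZ(x)$ with $h=\T(v)$. We verify the hypotheses of Lemma \ref{lem: two} with $h_l=\T(v_{n_l})$ for $j\leq l<J$.

We first show that the variation of $\Theta$ is negligible. By \eqref{eq: u}, the goodness of $n$ and $n'$, and the bound $K(\w_0)\leq\log R$,
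$$\|u-u_{n'}\|\leq K\sum_{i<r}\|D_{n',i}^{-1}\|\|Q_{n',i}\|\lesssim e^{-g(n'-n)}\log R.$$
Using this with $n'=n$ at both $\w$ and $\w_0$ gives $\|u\|\lesssim\log R$. Lemma \ref{lem: norms}(3) and (i) give $Re^{-\beta n}|z|\lesssim(\log R)^{-2}$. Now consider the identities
\begin{align*}
v-\Pi uy&=\Pi u(\Theta-\Theta(\w_0))z,\\
v-v_{n'}-\Pi(u-u_{n'})y&=\Pi u(\Theta-\Theta_{n'})z+\Pi(u-u_{n'})(\Theta_{n'}-\Theta(\w_0))z.
\end{align*}
By \eqref{eq: frame}, both $\Theta$ and $\Theta_{n'}$ are within $O(e^{-\beta n})$ of $\Theta(\w_0)$. Since $\beta>g$, the first line is $o(R^{-1})$ and the second is $o(R^{-1})e^{-g(n'-n)}$.

Next, Lemma \ref{lem: norms}(1) gives $|y|_{n'}\leq e^{-g(n'-n)}$. By (ii) and the definition of $G$,
$$\kappa_{n'}(\w)\leq\kappa_n(\w_0)K'e^{\ep gN/10}\leq R^{\ep/2}.$$
So Lemma \ref{lem: norms}(2) yields
$$|\eta\cdot(v-v_{n'})|\leq(K+o(1))e^{-g(n'-n)},\qquad\rho\|v-v_{n'}\|_\eta=o(1)e^{-g(n'-n)}.$$
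The vector $v_n$ is constant and $v(\w_0)=0$, so also $\rho\|v\|_\eta=o(1)$. It follows that
$$\|h-h_l\|\leq2Ke^{-g(l-j)},\qquad\|h-e^{\ii\phi}I\|=o(1).$$
Lemma \ref{lem: two} now gives $\operatorname{Var}(e^{\ii\phi})\leq9\delta^2=a^2\Delta_0/81$.

We contradict this using regularity. Let $t_i=|\eta_i^{(n)}||(\A^ny)_{>i}|$, so that $\sum_it_i=|y|_n$. By \eqref{eq: phase},
$$\phi=\text{const}+\sum_{i\leq p}t_i\langle e_i,(u\circ\s^n)e_i'\rangle$$
for constant unit vectors $e_i\in V_i$ and $e_i'\in V_{>i}$. Let $i$ be the dominant block. Applying \eqref{eq: angle} at $\s^n\w_0$, we find
$$\sum_{i'\neq i}t_{i'}\leq\frac{pK^2}\Gamma t_i=\frac{\sqrt{\Delta_0}}{4K}t_i.$$
In particular $t_i\geq a/2$. If $\phi'$ is an independent copy of $\phi$, then
$$\|\phi-\phi'\|_{L^2}\geq\sqrt{\Delta_0}\,t_i-2K\sum_{i'\neq i}t_{i'}\geq\frac{a\sqrt{\Delta_0}}4,\qquad|\phi-\phi'|\leq2K|y|_n\leq2.$$
Therefore
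$$\operatorname{Var}(e^{\ii\phi})=\frac12\,\E|e^{\ii\phi}-e^{\ii\phi'}|^2\geq\frac2{\pi^2}\|\phi-\phi'\|_{L^2}^2\geq\frac{a^2\Delta_0}{8\pi^2}>\frac{a^2\Delta_0}{81}.$$
This contradiction proves \eqref{eq: gap}.

\medskip\noindent\textbf{Step 5: Counting.}
For $\w\in\Omega_R$, let $X(\w)$ be the set of $x\in B(0,2)$ for which fewer than $\theta N$ good times fail to be tame. For such $x$, the set $S\subset\{0,\dots,N-1\}$ of regular times which are tame for $x$ omits at most $6\theta N$ elements.

Fix $S$ and a fiber of $\varpi_\w$. Let $Y$ be the set of points of $X(\w)$ in this fiber which give rise to $S$. On the fiber, $d_n(x,x')=|\Theta(\w)(x'-x)|_n$ is the distance of a norm. By Lemma \ref{lem: norms}(1), the $d_N$-diameter of $Y$ is $O(R^{-1}\log R)$, which is less than $a$.

We now descend from $n=N$ to $n=0$. Suppose all $d_{n+1}$-distances in a subset of $Y$ are less than $a$. Then all its $d_n$-distances are less than $\Lambda a$. If $n\in S$, they are less than $a$ by \eqref{eq: gap}. If $n\notin S$, a volume comparison splits the subset into at most $(7\Lambda)^d$ pieces of $d_n$-diameter less than $a$. Thus $Y$ is covered by $(7\Lambda)^{d(N-|S|)}$ sets of $d_0$-diameter at most $a$. By Lemma \ref{lem: norms}(3), each has Euclidean diameter $O(R^{-1}\log^2R)$.

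Sum over $S$ using \eqref{eq: theta}, and integrate over the fibers. The volume of $X(\w)$ is then $O(R^{k-d+(s-k)/4}\log^{2d}R)$. By \eqref{eq: density},
$$\widetilde m(X(\w))\lesssim R^{-(s-k)/2}\log^{2d}R.$$
Since $Z(x)$ vanishes off $\Omega_R$, Lemma \ref{lem: tame} and Fubini's theorem give
$$\int\|\E Z(x)\|^2\,d\widetilde m(x)\lesssim e^{-\gamma\theta N}+\int_{\Omega_R}\widetilde m(X(\w))\,d\PP=o(R^{-2c_1}).$$
The entry of $Z(x)$ of index $0$ is $F_\w(\varpi_\w x)$. So \eqref{eq: box} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of main theorems}\label{sec: proofs}

\subsection{Proof of Theorem \ref{thm: A}}
If $t<\dim m$, then $m$ is a countable sum of compactly supported measures, each of which gives mass $O(\varrho^t)$ to balls of radius $\varrho$. We treat the summands separately.

Suppose first that $\dim m>k$, and take $k<s<t<\dim m$. After rescaling, each summand $m'$ satisfies the hypothesis of Proposition \ref{prop: main} for all large $R$. Summing over $R=2^j$ shows that $\sum_j\|\psi_{2^j}*\varpi_\w m'\|_{L^1}<\infty$ almost surely. Hence $\varpi_\w m$ is almost surely absolutely continuous.

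Now suppose that $0<\dim m\leq k$. The inequality $\dim\varpi_\w m\leq\dim m$ always holds. For the converse, let $0<t<\dim m$ and $0<\ep<1$. We may assume that $m$ is compactly supported and has finite $t$-energy. We raise its dimension above $k$ by a convolution.

Let $\nu$ be a compactly supported Ahlfors regular measure on $\R^d$ of dimension $k-t+\ep$, and put $s=k+\ep/2<d$. Let $M$ be a $d\times d$ matrix with independent entries, uniform in $[-1,1]$. For $y\neq0$, the vector $My$ has density $O(|y|^{-d})$ and length $O(|y|)$. Therefore
$$\E|x+My|^{-s}\lesssim\max\{|x|,|y|\}^{-s}\leq|x|^{-t}|y|^{-(s-t)}.$$
It follows that $m*M\nu$ has finite $s$-energy for some $M$, which we fix. By the first case, $\varpi_\w m*\varpi_\w M\nu$ is absolutely continuous for almost every $\w$.

For such $\w$, let $E$ be any compact set with $\varpi_\w m(E)>0$. Then $E+\varpi_\w M(\operatorname{supp}\nu)$ has positive volume. It is a Lipschitz image of $E\times\operatorname{supp}\nu$, so
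$$k\leq\dim_HE+(k-t+\ep).$$
Thus $\dim\varpi_\w m\geq t-\ep$. Let $t\to\dim m$ and $\ep\to0$ along sequences. This proves that $\Theta^{-1}W_p$ has the Marstrand property for every fast frame $\Theta$. \qed

\subsection{Proof of Theorem \ref{thm: B}}
We prove the result for every ergodic $\mu$ satisfying \eqref{eq: Q}. Let $\mu^+$ be its one-sided marginal. By \eqref{eq: Q} and martingale convergence, almost every past has the following property.
\begin{itemize}
\item[($*$)] Given this past, each admissible finite continuation $\I$ has positive probability. Given also $\I$, the law of the remaining future is at most $C_0\mu^+$.
\end{itemize}
Fix $i<r$, and write $W=W_i$ and $k=k_i$.

\medskip\noindent\textbf{Case 1: Locally constant cocycles.}
Let $\F$ be generated by the coordinates $j<0$. Then $\A$ is adapted and $W$ depends only on the coordinates $j\geq0$. Suppose $W$ is not free. Then there are a past satisfying ($*$) and a $k$-dimensional subspace $U$ which conditionally almost surely meets $W$ nontrivially. Writing $A_\I$ for the product along $\I$, we obtain
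$$\mu\{W\cap A_\I U\neq\{0\}\}\geq C_0^{-1}\qquad\text{for every word }\I.$$

View the spaces $A_\I U$ as lines in $\wedge^k\R^d$, and let $D=\binom dk$. These lines are not contained in a finite union of proper subspaces, since the smallest such union would be invariant. So we can choose words $\I_1,\I_2,\dots$ inductively such that any $D$ of the corresponding lines are independent. The $k$-dimensional subspaces which meet a given $W$ nontrivially lie in a hyperplane of $\wedge^k\R^d$. Hence $W$ meets at most $D-1$ of the spaces $A_{\I_j}U$ nontrivially. Integrating gives $n/C_0\leq D-1$ for every $n$, which is absurd. So all the $W_i$ are free, and Theorem \ref{thm: A} applies.

\medskip\noindent\textbf{Case 2: Typical cocycles.}
Let $\F$ be generated by the coordinates $j\leq0$. Write $x\vee y^+$ for the point which agrees with $x$ in these coordinates and continues with the sequence $y^+$, when this is admissible. Fix one admissible continuation of each symbol. Let $x^*$ be obtained from $x$ by replacing the coordinates $j>0$ with the continuation of $x_0$.

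Put $\Theta(x)=H^u_{x,x^*}$ and $x^{(n)}=\s^{-n}((\s^nx)^*)$. The conjugate cocycle
$$\Theta(\s x)\A(x)\Theta(x)^{-1}=\A(x^{(1)})H^u_{x^*,x^{(1)}}$$
is adapted, and its Oseledets subspaces are the $\Theta W_i$. We have $\|\Theta(x)-\Theta(x^{(n)})\|\lesssim2^{-\alpha n}$, while fiber-bunching gives $\lambda_1-\lambda_r<\alpha\log2$. So $\Theta$ is a fast frame, and it suffices to show that $\Theta W$ is free.

For every $x$, let $W(x)$ be the space of vectors whose upper forward growth rate is less than $\lambda_i$. This family is invariant under the cocycle and the stable holonomies. Let $\mathcal K$ be the set of pairs $(x,U)$ with $\dim U=k$ and
$$\mu^+\big\{y^+:\ H^u_{x\vee y^+,x}W(x\vee y^+)\cap U\neq\{0\}\big\}\geq C_0^{-1}.$$
For fixed $y^+$, the subspace $H^u_{x\vee y^+,x}W(x\vee y^+)$ varies continuously with $x$. By Fatou's lemma, $\mathcal K$ is closed.

Suppose $\Theta W$ is not free. By ($*$), there is a pair $(x,U)$ such that $\mathcal K$ contains all the pairs
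$$\big(\s^ny,\ \A^n(y)H^u_{x,y}U\big),\qquad y=x\vee y^+,\quad n\geq0.$$
Their closure $\mathcal K_0\subset\mathcal K$ is invariant under forward iteration and under local unstable holonomies. By topological mixing, it contains a pair over the periodic point $o$.

Call a subspace a \textit{coordinate subspace} if it is spanned by eigenvectors of $P$. By pinching, the forward and the backward $P$-orbits of any subspace converge to coordinate subspaces. So $(o,U_0)\in\mathcal K_0$ for a coordinate subspace $U_0$. This pair is periodic, and hence $(z,H^u_{o,z}U_0)\in\mathcal K_0$ as well.

Let $n$ run over large multiples of the period of $o$. The $n$-th iterate of the last pair lies in $\mathcal K$. So for a set of $y^+$ of measure at least $C_0^{-1}$, the point $z^n=\s^{-n}(\s^nz\vee y^+)$ satisfies
\begin{equation}\label{eq: meet}
H^u_{z^n,z}W(z^n)\cap H^u_{o,z}U_0\neq\{0\}.
\end{equation}
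Choose $y^+$ for which this holds for infinitely many $n$, and for which $W'=H^u_{o\vee y^+,o}W(o\vee y^+)$ has codimension $k$. With $o^n=\s^{-n}(o\vee y^+)$, we have
$$W(z^n)=H^s_{o^n,z^n}H^u_{o,o^n}\A^n(o)^{-1}W'.$$
Now $o^n\to o$ and $z^n\to z$, and these two points agree beyond a coordinate independent of $n$. Also $\A^n(o)^{-1}W'$ converges to a coordinate subspace $W_\infty$. Passing to the limit in \eqref{eq: meet} gives
$$W_\infty\cap H^s_{z,o}H^u_{o,z}U_0\neq\{0\}.$$
So a $k\times k$ minor of $H^s_{z,o}H^u_{o,z}$ vanishes, contradicting twisting. \qed

\begin{rem}
In Case 2, the subspaces most relevant to $\mu_{\A,s}$ always exist: if $j\in\{\lfloor s\rfloor,\lceil s\rceil\}$ and $1\leq j<d$, then $j$ is one of the $k_i$. Suppose not. Then $\mu_{\A,s}$ is also an equilibrium state, with the same pressure, for the smaller potential $\varphi^s\cdot(\alpha_{j+1}/\alpha_j)^\ep$. For small $\ep>0$ this is a product of nonnegative powers of $\varphi^1,\dots,\varphi^d$, so it is quasi-multiplicative by \cite[Theorem E]{Park}. Comparing the two Gibbs properties bounds $\alpha_{j+1}(\A^n)/\alpha_j(\A^n)$ away from zero, which contradicts pinching.
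\end{rem}

\subsection{Proof of Theorem \ref{thm: C}}
In both parts $\Omega$ is a two-sided sequence space, $\F$ is generated by the coordinates $j<0$, and $\A$ depends only on $\w_0$.

(1) Here $W_i$ is independent of $\F$. The elements of $\wedge^{k_i}\R^d$ whose wedge product with the line $\wedge^{d-k_i}W_i$ vanishes almost surely form a proper subspace. Since $W_i(\s\w)=\A(\w)W_i(\w)$ is independent of $\A(\w)$, this subspace is invariant under the support of the law. By irreducibility it is zero for $i\leq p$. So $W_1,\dots,W_p$ are free.

(2) Take the two-sided extension of the digit process of $\tau=\sum_{j\geq0}\w_jb^{-j-1}$, and let $(\A(\w)f)(t)=f((t+\w_0)/b)$. Then
$$(\A^n(\w)f)(t)=f\Big(\sum_{j=0}^{n-1}\w_jb^{-j-1}+b^{-n}t\Big).$$
The exponents are $0,-\log b,\dots,-(d-1)\log b$, and $W_i$ consists of the polynomials vanishing to order at least $i$ at $\tau$. An $i$-dimensional space $U$ meets $W_i$ nontrivially only if its Wronskian, a nonzero polynomial, vanishes at $\tau$. As the entropy is positive, the conditional laws of $\tau$ given $\F$ have no atoms. So every $W_i$ is free. \qed

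\begin{rem}
Part (1) gives another route to the dimension formula for strongly separated self-affine measures \cite{BHR,Rap,LPZ}. Suppose all exterior powers are strongly irreducible and proximal. By \cite{BK,Fe23}, the sum of the first $k$ Ledrappier--Young partial dimensions is the dimension of the projection along almost every $W_k$. We now know this is $\min\{k,\dim m\}$. So the partial dimensions have the form $(1,\dots,1,*,0,\dots,0)$, which is the Lyapunov dimension formula.
\end{rem}

\subsection{Proof of Theorem \ref{thm: D}}
We may assume that $m$ is supported in the unit ball. Let $\PP$ be the two-sided Bernoulli measure with weights $q_a$, and let $\A(\w)$ be the linear part of $f_{\w_0}$. The map $f^n_\w=f_{\w_{n-1}}\circ\dots\circ f_{\w_0}$ has linear part $\A^n(\w)$, and $m=\E[f_\w^nm]$. By Proposition \ref{prop: LP} and the proof of Theorem \ref{thm: C}(1), Proposition \ref{prop: main} applies with $p=k=1$. Note that $\lambda_2<\lambda_1<0$.

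For a measure $\nu$ on $\R$, put $\mathsf N(\nu)=\|\psi*\nu\|_{L^1}$. This quantity is subadditive, translation invariant, and at most a constant times the mass. Define
$$\mathsf a(t)=\sup\{\mathsf N(\xi m):\ \xi\text{ is a linear functional with }|\xi|\geq e^t\}.$$
If $|\xi|=1$, then $\|\psi_R*\xi m\|_{L^1}\leq\mathsf a(\log R)$. So it suffices to prove that $\mathsf a(t)=O(t^{-2})$.

Fix $1<s_0<\dim m$, and then $\theta>0$ so small that
$$s:=s_0\frac{1-2\theta}{1+\theta}>1,\qquad2\theta<(1-\theta)\frac{\lambda_1-\lambda_2}{|\lambda_1|}.$$
Let $|\xi|=e^t$ with $t$ large. Put $n=\lfloor(1-\theta)t/|\lambda_1|\rfloor$ and $n'=\lfloor\theta n\rfloor$. We write $m=\E[f_\w^nf_{\w'}^{n'}m]$ with $\w,\w'$ independent. The first word will randomize the direction, and the second will provide the bound on small balls. All estimates below are uniform in $\xi$.

Decompose $\xi\circ\A^n(\w)=R(\w)\varpi_\w+\xi_\w$, where $R(\w)\in\R$ and $\xi_\w$ vanishes on $E_1(\w)$. By Oseledets' theorem, $|\xi_\w|\leq e^{t+n\lambda_2+o(n)}$. Let $\mathcal R$ be the set of powers of two in $[e^{(1-\theta)\theta t},e^{(1+\theta)\theta t}]$. Call $\w$ \textit{suitable} if
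$$|\xi_\w|\leq e^{-\theta t},\qquad\big|\log|R(\w)|-\theta t\big|\leq\theta^2t/2,\qquad\w\in\Omega_R\text{ for all }R\in\mathcal R.$$
By Proposition \ref{prop: LP} and the choice of $\theta$, this has probability $1-o(1)$ as $t\to\infty$.

Let $\varrho=e^{-(1-2\theta)\theta t}$. Call $\w'$ \textit{suitable} if $f_{\w'}^{n'}(\operatorname{supp}m)$ has diameter at most $\varrho$ and contains a point $x$ with $m(B(x,3\varrho))\leq\varrho^{s_0}$. This also has probability $1-o(1)$, since $s_0<\dim m$. Let
$$m'=\E\big[1_{\{\w'\text{ suitable}\}}f_{\w'}^{n'}m\big]\leq m.$$
Every ball of radius $\varrho$ has $m'$-measure at most $\varrho^{s_0}$. Hence $m'$, which does not depend on $\w$, satisfies the hypothesis of Proposition \ref{prop: main} for every $R\in\mathcal R$.

For suitable $\w$, dropping $\xi_\w$ changes $\mathsf N$ by $O(e^{-\theta t})$. Moreover, $\sum_{R\in\mathcal R}\widehat{\psi_R}=1$ on the spectrum of $\psi_{|R(\w)|}$. Therefore
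$$\mathsf N(\xi f_\w^nm')\lesssim e^{-\theta t}+\sum_{R\in\mathcal R}\|\psi_R*\varpi_\w m'\|_{L^1}.$$
By Proposition \ref{prop: main}, the pairs with both $\w$ and $\w'$ suitable contribute $O(e^{-c't})$ to $\mathsf N(\xi m)$, for some $c'>0$.

The other pairs have total probability $o(1)$. Since $(n+n')|\lambda_1|\leq(1-\theta^2)t$, Proposition \ref{prop: LP} shows that $|\xi\circ\A^n(\w)\A^{n'}(\w')|\geq e^{\theta^2t/2}$ outside an event of exponentially small probability. Decreasing $c'$ if needed and taking suprema, we obtain
$$\mathsf a(t)\leq Ce^{-c't}+o(1)\,\mathsf a(\theta^2t/2).$$
Thus the locally bounded function $\mathsf b(t)=t^2\mathsf a(t)$ satisfies $\mathsf b(t)\leq1+\frac12\mathsf b(\theta^2t/2)$ for all large $t$. Hence it is bounded. \qed

\begin{rem}
Two questions are left open. The first is whether freeness of $W_p$ alone suffices in Theorem \ref{thm: A}. The second is whether Theorem \ref{thm: D} holds for every projection of rank $k\geq2$, when $\dim m>k$ and all exterior powers are strongly irreducible and proximal.
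\end{rem}

\end{document}
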